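\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmJ}{Jarn\'{\i}k's Theorem}
\newtheorem*{thmBS}{Baker--Schmidt Theorem}
\newtheorem*{thmMTP}{Mass Transference Principle}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title{\bf A Baker--Schmidt Theorem for Algebraic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1970 Baker and Schmidt found the Hausdorff dimension of the set of real
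numbers that are approximable with exponent $\tau$ by algebraic numbers of
degree at most $d$. We treat the corresponding problem for algebraic points
of $\R^n$. For all $n$, $d$ and $\tau$ we determine the dimension, up to
multiplication of $\tau$ by a constant depending only on $n$. For large $d$
the answer is a staircase: when $d^{1/(k+1)}\ll\tau\ll d^{1/k}$, the
dimension exceeds the integer $k$ by a quantity comparable to
$(d/\tau^{k+1})^{k+1}$. The upper bound comes from covering the algebraic
points of bounded height by few subvarieties. The lower bound comes from a
construction of complete intersections together with mass transference. As
an application, we show that the points whose exponents of approximation
grow at least like a prescribed power of the degree always form a set of
integer dimension.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $\alpha=(\alpha_1,\dots,\alpha_n)\in\R^n$ be a point with algebraic
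coordinates. Its \emph{degree} is the degree of the field
$K=\Q(\alpha_1,\dots,\alpha_n)$. Its \emph{height} is
\[
M(\alpha):=\Nm(\fa)^{-1}\prod_{\sigma:K\to\C}
\max\{1,|\sigma\alpha_1|,\dots,|\sigma\alpha_n|\},
\]
where $\fa$ is the fractional ideal generated by
$1,\alpha_1,\dots,\alpha_n$. This is the Weil height relative to $K$, and
for $n=1$ it is the Mahler measure. Write $\cA_{n,d}$ for the set of such
points of degree at most $d$, and $\cA_{n,d}(X)$ for those which also
satisfy $M(\alpha)\le X$. With $|\cdot|$ denoting the maximum norm, we are
interested in the size of
\[
W_{n,d}(\tau):=\{\xi\in\R^n:|\xi-\alpha|<M(\alpha)^{-\tau}
\text{ for infinitely many }\alpha\in\cA_{n,d}\}.
\]

Two cases are classical. The first is approximation by rational points
\cite{Jarnik}.

\begin{thmJ}
For $\tau>0$ we have $\dimh W_{n,1}(\tau)=\min\{n,(n+1)/\tau\}$.
\end{thmJ}

The second is approximation on the line. It is a consequence of
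Sprind\v{z}uk's solution of Mahler's problem \cite{Sprindzuk} that
$W_{1,d}(\tau)$ has full Lebesgue measure for $\tau<d+1$ and is null for
$\tau>d+1$. The null sets were measured in \cite{BS}.

\begin{thmBS}
For $\tau>0$ we have $\dimh W_{1,d}(\tau)=\min\{1,(d+1)/\tau\}$.
\end{thmBS}

Beresnevich \cite{Beresnevich} and Bugeaud \cite{Bugeaud} refined these
statements to zero--full laws for Lebesgue and Hausdorff measures. See
\cite{BVsurvey} for a recent account.

In both theorems the upper bound is obtained by counting the approximating
points. Schmidt's estimate $\#\cA_{n,d}(X)\ll X^{d+n}$ \cite{SchmidtN} gives
in the same way
\begin{equation}\label{counting}
\dimh W_{n,d}(\tau)\le (d+n)/\tau .
\end{equation}
This says nothing when $\tau\le d/n$. A better count cannot help in that
range, because a coordinate axis already contains $\gg X^{d+1}$ points of
$\cA_{n,d}(X)$.

On the other hand, the critical exponent in $\R^n$ should only be of order
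$d^{1/n}$. This order of magnitude appears in the approach to algebraic
independence of Roy and Waldschmidt \cite{RW} and in Philippon's
approximation conjecture \cite{Philippon}; see also Massold \cite{Massold}.
Those works are concerned with the approximations that every point admits.
Schmidt \cite{SchmidtMK,SchmidtV} has studied approximation in $\R^n$ by
hypersurfaces and more general varieties. To our knowledge, the dimension of
$W_{n,d}(\tau)$ in the long range between $\tau=d^{1/n}$ and $\tau=d$ has
remained open, even in the plane.

\subsection{The Main Result}

With the convention $d^{1/0}=\infty$, define a non-increasing function of
$\tau>0$ by
\[
\Phi_{n,d}(\tau):=
\begin{cases}
n&\text{if }\tau\le d^{1/n},\\[1ex]
k+\left(\dfrac{d}{\tau^{k+1}}\right)^{k+1}
&\text{if }d^{1/(k+1)}<\tau\le d^{1/k},\quad 0\le k\le n-1.
\end{cases}
\]

\begin{theorem}\label{main}
For each $n\ge1$ there is a constant $C=C(n)\ge1$ such that, for all
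$d\ge1$ and all $\tau>0$,
\[
\Phi_{n,d}(C\tau)\ \le\ \dimh W_{n,d}(\tau)\ \le\ \Phi_{n,d}(\tau/C).
\]
Moreover, $W_{n,d}(\tau)$ has full Lebesgue measure if $\tau\le d^{1/n}/C$.
\end{theorem}

The point is that $C$ does not depend on $d$. For
$Cd^{1/(k+1)}<\tau\le d^{1/k}/C$ the theorem gives the integer part of the
dimension exactly, and the fractional part up to a bounded factor. In the
plane, for example,
\[
\dimh W_{2,d}(\tau)-1\asymp \frac{d^2}{\tau^4}
\qquad\text{for}\quad C\sqrt d<\tau\le d/C,
\]
with absolute implied constants. We do not obtain the exact value of the
dimension, since our two bounds come with different constants.

Let $\omega_d(\xi):=\sup\{\tau:\xi\in W_{n,d}(\tau)\}$. Since
$\Phi_{n,d}(\tau)<n$ for $\tau>d^{1/n}$, Theorem~\ref{main} contains the
expected statement about Lebesgue measure.

\begin{corollary}\label{ae}
For almost every $\xi\in\R^n$ and every $d\ge1$,
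\[
C^{-1}d^{1/n}\le\omega_d(\xi)\le Cd^{1/n}.
\]
\end{corollary}

\subsection{Structure of the paper}

Section~\ref{heuristic} explains the shape of $\Phi_{n,d}$.
Section~\ref{prelim} collects the tools we need concerning Hausdorff
measures, heights and lattices. In Section~\ref{cover} we prove the covering
theorem which takes the place of the count behind \eqref{counting}.
Theorem~\ref{main} is proved in Section~\ref{proof}, and in
Section~\ref{app} it is applied to the growth of $\omega_d(\xi)$ in $d$.

\section{Algebraic points on hypersurfaces}\label{heuristic}

The following parameter count is only motivation, and nothing later depends
on it.

Let $Q$ be an integer polynomial in $k+1$ variables, of degree $\Delta$ and
with coefficients of size $T$. Intersect the hypersurface $Q=0$ with $k$
others, of degree $e\ge\Delta$ and with coefficients of size $T^{e/\Delta}$.
The points of intersection have degree $d=\Delta e^k$ and height about
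$M=T^{(k+1)e^k}$.

Modulo $Q$, a polynomial of degree $e$ has about $\Delta e^k$ coefficients.
We therefore expect $M^{ce}$ points on the hypersurface, with $c$ of order
one, and they should approximate most of it with an exponent $\tau\asymp e$.
This accounts for $k$ dimensions. The number of choices for $Q$ is
$M^{\lambda}$ with $\lambda\asymp\Delta^{k+1}/e^k$, which should add a
further
\[
\frac{\lambda}{\tau}\asymp\left(\frac{\Delta}{\tau}\right)^{k+1}
\asymp\left(\frac{d}{\tau^{k+1}}\right)^{k+1}.
\]
To prove Theorem~\ref{main} we must show that these points are well
distributed, and that no other family of algebraic points in $\R^n$ does
substantially better.

\section{Preliminaries}\label{prelim}

We write $\|P\|$ for the largest modulus of a coefficient of a polynomial
$P$. From now on, the constants implied by $\ll$ and $O(\cdot)$ may depend
on $n$, on $\tau$, on the degrees involved and on other fixed data, but not
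on heights. Constants called $C,C_1,C_2$ depend only on $n$.

We often use Gelfond's inequality $\|PQ\|\asymp\|P\|\,\|Q\|$
\cite[\S1.6]{BG}. In particular, a divisor in $\Z[x_1,\dots,x_n]$ of a
non-zero polynomial $P$ has coefficients $O(\|P\|)$.

\subsection{Hausdorff measures and varieties}

We need the theorem of Beresnevich and Velani \cite{BVmtp} in the following
local form, which is a special case of \cite[Theorem 1]{AB}.

\begin{thmMTP}
Let $J\subset\R$ be an interval, $0<\sigma<1$, $y_i\in\R$ and $r_i\to0$. If
$\limsup B(y_i,r_i^\sigma)$ has full Lebesgue measure in $J$, then
$\cH^\sigma(J\cap\limsup B(y_i,r_i))=\infty$.
\end{thmMTP}

As in \cite{BVslice}, we shall apply it on fibres and then use a slicing
inequality \cite[Theorem 7.7]{Mattila}.

\begin{lemma}\label{slice}
Let $F\subset\R^k\times\R$ be a Borel set. If
$\cH^\sigma(\{y:(x,y)\in F\})=\infty$ for all $x$ in a set of positive
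Lebesgue measure, then $\dimh F\ge k+\sigma$.
\end{lemma}

A \emph{variety} will mean the zero set in $\C^n$ of a prime ideal of
$\Q[x_1,\dots,x_n]$. Its degree is the sum of the degrees of its complex
components. Suppose that $V$ is a variety and that $P$ is a rational
polynomial of degree at most $e$ which does not vanish on all of $V$. By the
theorems of Krull and B\'ezout, $V\cap\{P=0\}$ is a union of varieties of
dimension $\dim V-1$ whose degrees sum to at most $e\deg V$.

A variety of degree $D$ is cut out by polynomials of degree at most $D$.
Wongkew's bound for the volume of tubes \cite{Wongkew} therefore gives the
following.

\begin{lemma}\label{tube}
Let $V$ be a variety of dimension $j$ and degree at most $D$, and let
$B\subset\R^n$ be a ball. For $0<\rho\le1$, the set $V\cap B$ can be covered
by $O(\rho^{-j})$ balls of radius $\rho$. The implied constant depends only
on $n$, $D$ and $B$.
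\end{lemma}

\subsection{Heights}

The next two lemmas are forms of Siegel's lemma and of the arithmetic
B\'ezout inequality. We include the short proofs.

\begin{lemma}\label{siegel}
There is a constant $c=c(n,d,e)$ with the following property. Let $S$ be a
set of $h\ge2d$ monomials of degree at most $e$, and let $X\ge1$. Let
$\cP(S,X)$ be the set of non-zero integer combinations $P$ of these
monomials with $\|P\|\le cX^{2e/h}$. Then every $\alpha\in\cA_{n,d}(X)$ is a
zero of some $P\in\cP(S,X)$, and
\begin{equation}\label{cost}
\#\cP(S,X)\ll X^{2e}.
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{cost} is immediate. Given $\alpha$, put
$A_\sigma=\max\{1,|\sigma\alpha|\}$ and consider the $(H+1)^h$ combinations
$P$ with coefficients in $\{0,\dots,H\}$. The values $P(\alpha)$ lie in
$\fa^e$ and satisfy $|\sigma P(\alpha)|\le hHA_\sigma^e$ for all $\sigma$.

Divide the interval that this bound allows for the real number $P(\alpha)$
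into $L=\lfloor(2hH)^dX^e\rfloor+1$ equal parts. If two values lie in the
same part, the norm of their difference has modulus at most
\[
L^{-1}(2hH)^d\prod_\sigma A_\sigma^e<\Nm(\fa^e),
\]
so they are equal. Two such values exist once $H^{h-d}\ge2(2h)^dX^e$. Since
$h-d\ge h/2$, we may take $H\le cX^{2e/h}$.
\end{proof}

It will be important that the exponent in \eqref{cost} does not involve $h$
or $d$.

\begin{lemma}\label{bezout}
Let $F_1,\dots,F_m\in\Z[x_1,\dots,x_m]$ have degrees at most
$e_1,\dots,e_m$, and put $D=e_1\cdots e_m$. Let $\alpha\in\R^m$ be a common
zero at which the Jacobian determinant does not vanish. Then
$\alpha\in\cA_{m,D}$ and
\[
M(\alpha)\ll\prod_{i=1}^m\|F_i\|^{D/e_i}.
\]
\end{lemma}

\begin{proof}
We use a perturbed resultant, as in \cite{Canny}. Let $R(u,t)$ be the
resultant of the forms
\[
u_0x_0+\dots+u_mx_m,\qquad x_0^{e_i}F_i(x/x_0)+tx_i^{e_i}\quad(1\le i\le m).
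\]
It is an integer polynomial, homogeneous of degree $D$ in $u$, with
$\|R\|\ll\prod\|F_i\|^{D/e_i}$. It is non-zero because its leading
coefficient in $t$ is $\pm u_0^D$. Let $R_0(u)$ be its lowest non-zero
coefficient in $t$.

For small $t$, the perturbed equations have a zero $\alpha(t)$ which tends
to $\alpha$ as $t\to0$, and $R(u,t)=0$ whenever
$u_0=-\sum u_i\alpha_i(t)$. Dividing by the lowest power of $t$ and letting
$t\to0$, we see that $\ell_\alpha:=u_0+\sum u_i\alpha_i$ divides $R_0$.
Hence $\alpha$ is algebraic, the forms $\ell_{\sigma\alpha}$ are distinct
factors of $R_0$, and $\alpha$ has degree at most $D$.

By Gauss's lemma, $\Nm(\fa)^{-1}\prod_\sigma\ell_{\sigma\alpha}$ is a
primitive integer polynomial, so it divides $R_0$ in $\Z[u]$. Gelfond's
inequality now gives $M(\alpha)\ll\|R_0\|$.
\end{proof}

\subsection{Integer combinations with prescribed coefficients}

Following \cite{KM}, a function $F$ is \emph{$(A,\gamma)$-good} on an open
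set if, for every ball $B$ in that set and every $\rho>0$, the inequality
$|F|<\rho\sup_B|F|$ holds on a proportion at most $A\rho^\gamma$ of $B$.

Let $B\subset\R^m$ be a ball and $N\ge2$. We call a continuous map
$f=(1,f_2,\dots,f_N)$ on the concentric ball $3^NB$
\emph{$(A,\gamma)$-admissible for $B$} if $|f|\le A$ on $B$ and, for every
$c\in\R^N$, the function $c\cdot f$ is $(A,\gamma)$-good on $3^NB$ and
satisfies $\sup_B|c\cdot f|\ge|c|/A$. The vector of all monomials up to a
given positive degree is admissible for any ball, with suitable constants
\cite[Lemma 3.2]{BKM}.

For $Y\ge1$ and $x\in B$, define a norm on $\R^N$ by
\[
\|a\|_{x,Y}:=\max\{Y^{N-1}|a\cdot f(x)|,\ |a_2|/Y,\dots,|a_N|/Y\}.
\]
The non-divergence estimate of Kleinbock and Margulis
\cite[Theorem 5.4]{KM} shows that, for admissible $f$ and $\rho>0$,
\begin{equation}\label{qnd}
\operatorname{Leb}\{x\in B:\|a\|_{x,Y}<\rho
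\text{ for some }a\in\Z^N\setminus\{0\}\}\ll\rho^\gamma .
\end{equation}
The implied constant depends only on $B$, $N$, $A$ and $\gamma$.

Say that $x$ is \emph{$(T,\eps)$-regular} for $f$ if, for every $c\in\R^N$
with $c\cdot f(x)=0$, there is $a\in\Z^N$ such that
\[
|a-c|\le T^{1-\eps/(3N)}\qquad\text{and}\qquad
|a\cdot f(x)|\le T^{1-N+\eps}.
\]
The use of successive minima to prescribe integer polynomials goes back to
Davenport and Schmidt \cite{DS}. It was combined with non-divergence in
\cite{BBG}.

\begin{lemma}\label{regular}
Let $f$ be $(A,\gamma)$-admissible for $B$ and let $0<\eps<1$. There are
$\eta>0$ and $T_0$, depending only on $B,N,A,\gamma,\eps$, such that for
$T\ge T_0$ every $x\in B$ outside a Borel set of measure at most $T^{-\eta}$
is $(T,\eps)$-regular.
\end{lemma}

\begin{proof}
Put $Y=T^{1-\eps/N}$ and $\rho=T^{-\eps/(2N^2)}$, and let $x$ lie outside
the set in \eqref{qnd}. The unit ball of $\|\cdot\|_{x,Y}$ has volume $2^N$,
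and the first minimum of $\Z^N$ is at least $\rho$. By Minkowski's second
theorem, the last minimum is at most $\rho^{1-N}\le T^{\eps/(2N)}$. So for
each $c\in\R^N$ there is $a\in\Z^N$ with $\|a-c\|_{x,Y}\le NT^{\eps/(2N)}$.

If $c\cdot f(x)=0$, this means that
\[
|a\cdot f(x)|\le NT^{1-N+\eps-\eps/(2N)},\qquad
|a_i-c_i|\le NT^{1-\eps/(2N)}\quad(i\ge2).
\]
Since $f_1=1$ and $|f|\le A$, it follows that
$|a_1-c_1|\ll T^{1-\eps/(2N)}$ too. For large $T$ these bounds imply
regularity.
\end{proof}

\section{The covering theorem}\label{cover}

We now show that the points of $\cA_{n,d}(X)$ lie on far fewer varieties
than their number would suggest. Cutting by auxiliary polynomials chosen
according to a Hilbert function is a familiar device in transcendence theory
and incidence geometry; see, for example, \cite{Philippon,Walsh}. Here we
keep the degree of all the cuts fixed and count the possible outcomes.

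\begin{theorem}\label{covering}
Let $1\le k\le n-1$, and let $e\ge1$ be an integer such that
$N:=\binom{e+k+1}{k+1}\ge2d$. Put
\[
\lambda:=C_1\,\frac{d^{k+1}}{e^{k(k+2)}},
\]
where $C_1=C_1(n)$ is sufficiently large. Then for every $X\ge1$ the set
$\cA_{n,d}(X)$ is contained in the union of $O(X^{2ne})$ varieties of
dimension $k-1$ and $O(X^\lambda)$ varieties of dimension $k$, all of degree
at most $e^n$.
\end{theorem}

\begin{proof}
For a variety $V$, let $h(V)$ be the dimension of the space of rational
polynomials of degree at most $e$ restricted to $V$. Fix a set $S(V)$ of
$h(V)$ monomials of degree at most $e$ whose restrictions form a basis. No
non-zero rational combination of $S(V)$ vanishes on $V$.

\medskip
\noindent\emph{Descending to dimension $k$.}
If $\dim V\ge k+1$, then some $k+1$ coordinates are algebraically
independent on $V$, and so $h(V)\ge N\ge2d$. Put $\cV_0=\{\C^n\}$. For
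$j<n-k$, let $\cV_{j+1}$ consist of the components over $\Q$ of the sets
\[
V\cap\{P=0\},\qquad V\in\cV_j,\quad P\in\cP(S(V),X).
\]
By induction and Lemma~\ref{siegel}, the family $\cV_j$ covers
$\cA_{n,d}(X)$. It consists of $O(X^{2ej})$ varieties of dimension $n-j$ and
degree at most $e^j$.

\medskip
\noindent\emph{The last cut.}
For a set $I$ of $k+1$ coordinates, let $S_I$ be the set of the $N$
monomials of degree at most $e$ in these coordinates. Call $V\in\cV_{n-k}$
\emph{exceptional} if
\begin{itemize}
\item[(i)] $h(V)<2d$, and
\item[(ii)] for every $I$, some member of $\cP(S_I,X)$ vanishes on $V$.
\end{itemize}
If (i) fails, we cut $V$ by the members of $\cP(S(V),X)$. If (ii) fails for
some $I$, we cut $V$ by the members of $\cP(S_I,X)$. In either case every
cut lowers the dimension, and by Lemma~\ref{siegel} the cuts cover
$V\cap\cA_{n,d}(X)$. The points on non-exceptional varieties are therefore
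covered by $O(X^{2e(n-k+1)})=O(X^{2ne})$ varieties of dimension $k-1$ and
degree at most $e^n$.

\medskip
\noindent\emph{Counting exceptional varieties.}
Let $V$ be exceptional. Some $k$ coordinates are algebraically independent
on $V$. There are only finitely many possibilities for these, so assume that
they are $x_1,\dots,x_k$.

Fix $i>k$. The polynomials in $\Q[x_1,\dots,x_k,x_i]$ that vanish on $V$
form a prime ideal of height one. It is generated by a primitive integer
polynomial $Q_i$, which involves $x_i$. Let $\Delta_i\ge1$ be its degree. By
(ii), $Q_i$ divides a member of some $\cP(S_I,X)$, so
\begin{equation}\label{Qheight}
\Delta_i\le e\qquad\text{and}\qquad\|Q_i\|\ll X^{2e/N}.
\end{equation}

Among the polynomials of degree at most $e$ in these $k+1$ variables, the
multiples of $Q_i$ have codimension equal to the number of monomials whose
degree lies in $(e-\Delta_i,e]$. The number of monomials of degree exactly
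$j$ increases with $j$, so this codimension is at least $\Delta_iN/(e+1)$.
It is also at most $h(V)$. Hence (i) gives
\begin{equation}\label{Qdegree}
1\le\Delta_i<\Delta:=2d(e+1)/N.
\end{equation}

Thus $Q_i$ has at most $(2\Delta)^{k+1}$ coefficients. By \eqref{Qheight},
the number of possible tuples $(Q_{k+1},\dots,Q_n)$ is $O(X^{\lambda'})$,
where
\[
\lambda'=n\,(2\Delta)^{k+1}\,\frac{2e}{N}.
\]
Since $N\ge(e+1)e^k/(k+1)!$, we have $\Delta\le2(k+1)!\,d/e^k$ and
$2e/N\le2(k+1)!/e^k$. So $\lambda'\le\lambda$ for a suitable $C_1$.

Finally, let $V'$ be a component over $\Q$ of $\{Q_{k+1}=\dots=Q_n=0\}$
which contains $V$. The coordinates $x_1,\dots,x_k$ are algebraically
independent on $V'$, and the others are algebraic over them. Hence
$\dim V'=k$ and $V'=V$. By B\'ezout's theorem each tuple therefore arises
from at most $e^n$ varieties, and the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

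\subsection{Strategy}

The theorem will follow from two propositions. The first is deduced from
Theorem~\ref{covering}, with $e$ chosen so that the varieties of dimension
$k-1$ contribute at most $k$ to the Hausdorff dimension.

\begin{proposition}\label{upper}
There is $C_2=C_2(n)$ such that, if $0\le k\le n-1$ and
$\tau\ge C_2d^{1/(k+1)}$, then
\[
\dimh W_{n,d}(\tau)\le k+\left(\frac{d}{(\tau/C_2)^{k+1}}\right)^{k+1}.
\]
\end{proposition}

The second carries out the construction of Section~\ref{heuristic}.

\begin{proposition}\label{lower}
Let $k\ge1$ and $1\le\Delta\le E$ be integers, and put
\[
e=(k+1)E,\qquad\mu=(k+1)e^k,\qquad N_1=\binom{\Delta+k+1}{k+1}.
\]
Suppose that $\Delta e^k\le d$ and $0<\tau\le E/(k+1)^k$, and let
$s=N_1/(\mu\tau)$. Then
\[
\dimh W_{k+1,d}(\tau)\ge k+\min\{1,s\}.
\]
If $s>1$, then $W_{k+1,d}(\tau)$ has full Lebesgue measure.
\end{proposition}

The difficulty in Proposition~\ref{lower} is that algebraic points have to
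be distributed along infinitely many hypersurfaces at once, with uniform
estimates. We deal with this by using only hypersurfaces close to a fixed
model (Section~\ref{model}). We show that most of each of them is well
approximated (Section~\ref{points}), and that the well approximated parts
come close to almost every point (Section~\ref{full}). Mass transference
then finishes the argument (Section~\ref{transfer}).

\subsection{Proof of Proposition~\ref{upper}}

Fix a ball $B\subset\R^n$ and let $X$ run through the powers of $2$. Suppose
that $\cA_{n,d}(X)\cap B$ can be covered by $O(X^\theta)$ balls of radius
$X^{-\tau}$. Then so can the union of the balls $B(\alpha,M(\alpha)^{-\tau})$
with $\alpha\in\cA_{n,d}\cap B$ and $X/2<M(\alpha)\le X$. Each
$\cA_{n,d}(X)$ is finite, so a point of $W_{n,d}(\tau)$ in the interior of
$B$ lies in infinitely many of these unions. If the supposition holds for
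every $B$, it follows that $\dimh W_{n,d}(\tau)\le\theta/\tau$.

Let $k=0$. Each coordinate of a point of $\cA_{n,d}(X)$ has degree at most
$d$ and Mahler measure at most $X$. We may therefore take
$\theta=n(d+1)\le2nd$, which is enough.

Let $k\ge1$ and put $e=\lfloor\tau/(2n)\rfloor$. If $C_2$ is large, then
$e\ge\tau/(4n)$ and $\binom{e+k+1}{k+1}\ge2d$. By Theorem~\ref{covering} and
Lemma~\ref{tube}, the number of balls required is
\[
\ll X^{2ne+(k-1)\tau}+X^{\lambda+k\tau}\ll X^{\lambda+k\tau}.
\]
The dimension is therefore at most
\[
k+\frac{\lambda}{\tau}\le
k+C_1(4n)^{k(k+2)}\,\frac{d^{k+1}}{\tau^{(k+1)^2}},
\]
which gives the stated bound when $C_2$ is large. \qed

\subsection{A compact family of hypersurfaces}\label{model}

We turn to Proposition~\ref{lower}. Write points of $\R^{k+1}$ as
$\xi=(x,y)$ with $x\in\R^k$. Let $S$ be the set of monomials
\[
x_1^{a_1}\cdots x_k^{a_k}y^b,\qquad 0\le a_1<\Delta,\quad
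0\le a_2,\dots,a_k,b\le E.
\]
There are $N_2:=\Delta(E+1)^k$ of them. They have degree at most $e$, and
they include $1,y,x_2,\dots,x_k$.

Our models are the polynomials
\[
F_t:=y-x_1^\Delta-t\qquad(t\in\R).
\]
For $\xi=(x,y)$ put $t(\xi)=y-x_1^\Delta$, so that $F_{t(\xi)}$ vanishes at
$\xi$. Fix a point $\xi^0=(x^0,y^0)$ with $x_1^0\ne0$, and let
$t_0=t(\xi^0)$.

Let $\cQ$ be a small closed ball centred at $F_{t_0}$ in the
$N_1$-dimensional space of real polynomials of degree at most $\Delta$. By
the implicit function theorem, we can choose $\cQ$, a ball $B_0$ about $x^0$
and an interval $J_0$ about $y^0$ with the following properties. For all
$Q\in\cQ$,
\begin{equation}\label{derivs}
\partial_yQ\ge\tfrac12\quad\text{and}\quad|\partial_{x_1}Q|\gg1
\qquad\text{on }B_0\times J_0,
\end{equation}
and the zero set of $Q$ in $B_0\times J_0$ is the graph of a function
$g_Q:B_0\to J_0$. Moreover, $g_Q(x)$ is analytic in $(Q,x)$ on a
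neighbourhood of $\cQ\times\overline{B_0}$. Let $f_Q(x)\in\R^{N_2}$ be the
vector of values of the monomials of $S$ at $(x,g_Q(x))$, with the constant
monomial first.

\begin{lemma}\label{uniform}
If $\cQ$ is small enough, then for every sufficiently small ball $B$ centred
at $x^0$ there are $A,\gamma>0$ such that all the maps $f_Q$, $Q\in\cQ$, are
$(A,\gamma)$-admissible for $B$.
\end{lemma}

\begin{proof}
For $Q=F_{t_0}$ the components of $f_Q$ are the polynomials
$x_1^{a_1}\cdots x_k^{a_k}(x_1^\Delta+t_0)^b$. Their leading monomials
$x_1^{a_1+\Delta b}x_2^{a_2}\cdots x_k^{a_k}$ are distinct, because
$a_1<\Delta$. So they are linearly independent. Let $l$ be their largest
degree.

If $\max_{i\ge2}|c_i|=1$, then $c\cdot f_Q$ is a non-constant polynomial,
and hence
\[
\max_{1\le|\beta|\le l}|\partial_\beta(c\cdot f_Q)(x^0)|>0.
\]
The left-hand side is continuous in $(c,Q)$ and does not depend on $c_1$. So
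it is bounded away from zero for all such $c$ and all $Q\in\cQ$, provided
that $\cQ$ is small.

Now \cite[Proposition 3.4]{BKM} states the following. Suppose that a family
of $C^l$ functions has gradients forming a compact set in $C^{l-1}$, and
satisfies a uniform lower bound of this kind at $x^0$. Then its members are
$(A,\gamma)$-good on a common neighbourhood of $x^0$, with common constants.
This applies to our functions. Goodness is invariant under scaling and holds
for constant functions, so it holds for all $c\in\R^{N_2}$.

Let $3^{N_2}B$ lie in this neighbourhood. The quantity $\sup_B|c\cdot f_Q|$
is positive and continuous on the compact set $\{|c|=1\}\times\cQ$, so it
is bounded below there. Finally, $|f_Q|$ is uniformly bounded on $B$. The
lemma follows on increasing $A$.
\end{proof}

Fix such a $\cQ$. Then fix $B$, and an interval $J\subset J_0$ about $y^0$,
so small that $F_{t(\xi)}$ lies in the concentric ball $\frac12\cQ$ for all
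$\xi\in B\times J$.

Let $T$ run through the large powers of $2$, and put
\[
\cQ_T:=\{Q\in\cQ:TQ\text{ has integer coefficients}\},\qquad
U:=T^{e/\Delta}\ge T.
\]
Then $\#\cQ_T\ll T^{N_1}$. By Lemmas~\ref{regular} and~\ref{uniform} there
is $\eta>0$ with the following property. For each large $T$ and each
$Q\in\cQ_T$ there is a Borel set $\Sigma_{Q,T}\subset B$ such that
\begin{equation}\label{bad}
\operatorname{Leb}(\Sigma_{Q,T})\le T^{-\eta}
\end{equation}
and every $x\in B\setminus\Sigma_{Q,T}$ is $(U,\frac12)$-regular for $f_Q$.

\subsection{Constructing algebraic points}\label{points}

\begin{lemma}\label{construct}
Let $T$ be large, $Q\in\cQ_T$ and $x\in B\setminus\Sigma_{Q,T}$. Put
$\zeta=(x,g_Q(x))$. Then there is $\alpha\in\cA_{k+1,d}$ with
\[
M(\alpha)\ll T^\mu\qquad\text{and}\qquad|\alpha-\zeta|\ll T^{-\mu\tau-1}.
\]
The implied constants are independent of $T$, $Q$ and $x$.
\end{lemma}

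\begin{proof}
Consider the linear polynomials
\[
L_1=y-\zeta_{k+1},\qquad L_i=x_i-\zeta_i\quad(2\le i\le k).
\]
They are real combinations of $S$ and vanish at $\zeta$. Apply regularity to
the coefficient vectors of $UL_1,\dots,UL_k$. This gives integer
combinations $P_1,\dots,P_k$ of $S$ such that
\begin{equation}\label{Pi}
\|U^{-1}P_i-L_i\|\le U^{-1/(6N_2)},\qquad
|U^{-1}P_i(\zeta)|\le U^{-N_2+1/2}.
\end{equation}

The polynomial map
\[
G:=(Q,\ U^{-1}P_1,\dots,U^{-1}P_k):\R^{k+1}\to\R^{k+1}
\]
has bounded degree and bounded coefficients. By \eqref{Pi}, its Jacobian
determinant at $\zeta$ is $\pm\partial_{x_1}Q(\zeta)+o(1)$ as $T\to\infty$,
uniformly in $Q$ and $x$. By \eqref{derivs} this is bounded away from zero.
Also $|G(\zeta)|\le U^{-N_2+1/2}$. For large $T$, the inverse function
theorem therefore gives a real zero $\alpha$ of $G$, at which the Jacobian
determinant is non-zero, with
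\[
|\alpha-\zeta|\ll U^{-N_2+1/2}=T^{-e(E+1)^k+e/(2\Delta)}\le T^{-eE^k-1}.
\]
Here we used $(E+1)^k\ge E^k+1$ and $e\ge2$. The assumption on $\tau$ is
equivalent to $\mu\tau\le eE^k$, so the second claim follows.

Now apply Lemma~\ref{bezout} to $TQ,P_1,\dots,P_k$, with degree bounds
$\Delta,e,\dots,e$. It shows that $\alpha$ has degree at most
$\Delta e^k\le d$ and that
\[
M(\alpha)\ll T^{e^k}U^{k\Delta e^{k-1}}=T^{(k+1)e^k}=T^\mu.\qedhere
\]
\end{proof}

For $x\in B$ let
\[
Z_T(x):=\{g_Q(x):Q\in\cQ_T,\ x\notin\Sigma_{Q,T}\}.
\]
By Lemma~\ref{construct} there is $\kappa>0$ such that, for large $T$,
whenever $y$ is within $\kappa T^{-\mu\tau}$ of $Z_T(x)$ there is
$\alpha\in\cA_{k+1,d}$ with
\[
|(x,y)-\alpha|<2\kappa T^{-\mu\tau}\le M(\alpha)^{-\tau}.
\]
Let $\Lambda_x$ be the set of $y$ which are within $\kappa T^{-\mu\tau}$ of
$Z_T(x)$ for infinitely many $T$. For $y\in\Lambda_x$ the corresponding
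points $\alpha$ converge to $(x,y)$. Infinitely many of them are distinct
unless $(x,y)$ is itself algebraic. Thus, apart from a countable set,
\begin{equation}\label{inclusion}
\{(x,y):x\in B,\ y\in\Lambda_x\}\subset W_{k+1,d}(\tau).
\end{equation}

\subsection{A full measure statement}\label{full}

\begin{lemma}\label{fullmeasure}
Let $0<\eps<\min\{\eta,1\}$. For almost every $(x,y)\in B\times J$ and all
sufficiently large $T$, the point $y$ is at distance at most
$2T^{-N_1+\eps}$ from $Z_T(x)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{regular} to the vector of all monomials of degree at most
$\Delta$, on a ball containing $B\times J$. By the Borel--Cantelli lemma,
almost every $\xi=(x,y)$ is $(T,\eps)$-regular for all large $T$. Take $c$
to be the coefficient vector of $TF_{t(\xi)}$. Since
$F_{t(\xi)}\in\frac12\cQ$, for large $T$ we obtain $Q\in\cQ_T$ with
$|Q(\xi)|\le T^{-N_1+\eps}$. By \eqref{derivs},
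\begin{equation}\label{near}
|y-g_Q(x)|\le2T^{-N_1+\eps}.
\end{equation}

It remains to rule out $x\in\Sigma_{Q,T}$. By \eqref{bad}, the set of
$(x,y)$ for which some $Q\in\cQ_T$ satisfies both \eqref{near} and
$x\in\Sigma_{Q,T}$ has measure
\[
\ll T^{N_1}\cdot T^{-\eta}\cdot T^{-N_1+\eps}=T^{\eps-\eta}.
\]
This is summable over the powers of $2$, so almost every point lies in only
finitely many of these sets.
\end{proof}

\subsection{Proof of Proposition~\ref{lower}}\label{transfer}

Suppose that $s>1$. Choose $\eps$ in Lemma~\ref{fullmeasure} so that
$N_1-\eps>\mu\tau$. Then $y\in\Lambda_x$ for almost every
$(x,y)\in B\times J$. By \eqref{inclusion}, $W_{k+1,d}(\tau)$ has full
measure near $\xi^0$. Since $\xi^0$ was an arbitrary point off the
hyperplane $x_1=0$, it has full measure in $\R^{k+1}$.

Suppose that $s\le1$, and let $0<\sigma<s$. Choose $\eps$ so that
$N_1-\eps>\sigma\mu\tau$. Then $(\kappa T^{-\mu\tau})^\sigma>2T^{-N_1+\eps}$
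for large $T$. By Lemma~\ref{fullmeasure} and Fubini's theorem, for almost
every $x\in B$ the intervals of radius $(\kappa T^{-\mu\tau})^\sigma$
centred at the points of $Z_T(x)$ have a $\limsup$ set of full measure in
$J$. The Mass Transference Principle gives $\cH^\sigma(\Lambda_x)=\infty$
for these $x$. By \eqref{inclusion} and Lemma~\ref{slice},
\[
\dimh W_{k+1,d}(\tau)\ge k+\sigma.
\]
Letting $\sigma\to s$ completes the proof. \qed

\subsection{Choosing the parameters}

We now prove Theorem~\ref{main}, with $C\ge C_2$ sufficiently large in terms
of $n$.

The upper bound is trivial if $\tau/C\le d^{1/n}$. Otherwise it follows from
Proposition~\ref{upper}, applied to the integer $k$ with
$d^{1/(k+1)}<\tau/C\le d^{1/k}$.

For the lower bound, note that appending zero coordinates changes neither
degree nor height. Hence
\begin{equation}\label{embed}
W_{m,d}(\tau)\times\{0\}\subset W_{n,d}(\tau)\qquad(m\le n).
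\end{equation}
If $\tau\le1$, then $W_{n,d}(\tau)$ has full measure by Dirichlet's theorem.
If $C\tau>d$, then
\[
\Phi_{n,d}(C\tau)=\frac{d}{C\tau}\le\min\Big\{1,\frac{d+1}{\tau}\Big\},
\]
and we use \eqref{embed} and the Baker--Schmidt Theorem. If $n=1$ and
$C\tau\le d$, then $W_{1,d}(\tau)$ has full measure, as recalled in the
introduction.

In the remaining cases $\tau>1$, and there is a largest
$k\in\{1,\dots,n-1\}$ with $C\tau\le d^{1/k}$. For this $k$,
\begin{equation}\label{target}
\Phi_{n,d}(C\tau)=k+\min\Big\{1,\Big(\frac{d}{(C\tau)^{k+1}}\Big)^{k+1}\Big\}.
\end{equation}
Put
\[
c_k=(k+1)^{k+1}(k+1)!,\qquad E=\lceil c_k\tau\rceil,\qquad e=(k+1)E,\qquad
\Delta=\min\{E,\lfloor d/e^k\rfloor\}.
\]
We have $e\le2(k+1)c_k\tau\le C\tau$, so $\Delta\ge1$. The hypotheses of
Proposition~\ref{lower} are therefore satisfied.

\medskip
\noindent\emph{Case 1: $\Delta=E$.} Here $N_1>E^{k+1}/(k+1)!$ and
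$\mu=(k+1)^{k+1}E^k$, so $s>E/(c_k\tau)\ge1$. Thus $W_{k+1,d}(\tau)$ has
full measure. This case always occurs when $C\tau\le d^{1/n}$, for then
$k=n-1$ and $d/e^k\ge e\ge E$. This proves the last assertion of the
theorem.

\medskip
\noindent\emph{Case 2: $\Delta=\lfloor d/e^k\rfloor$.} Here
$N_1\ge(d/e^k)^{k+1}/(k+1)!$, so
\[
s\ge\frac{d^{k+1}}{(k+1)\,(k+1)!\,e^{k(k+2)}\,\tau}
\ge\Big(\frac{d}{(C\tau)^{k+1}}\Big)^{k+1}.
\]
The last step holds for large $C$ because $e\le2(k+1)c_k\tau$.

\medskip
In both cases, Proposition~\ref{lower}, \eqref{embed} and \eqref{target}
give $\dimh W_{n,d}(\tau)\ge\Phi_{n,d}(C\tau)$. \qed

\section{An application of Theorem~\ref{main}: growth of the exponents}
\label{app}

For $\xi\in\R^n$ define
\[
\beta(\xi):=\limsup_{d\to\infty}\frac{\log\omega_d(\xi)}{\log d}.
\]
By Corollary~\ref{ae}, $\beta(\xi)=1/n$ almost everywhere. A point can have
a larger value because it lies in a rational subspace of lower dimension.
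The next result shows that, as far as Hausdorff dimension can detect, these
are already the largest exceptional sets.

\begin{theorem}\label{growth}
For every $b>0$,
\[
\dimh\{\xi\in\R^n:\beta(\xi)\ge b\}=\min\{n,\lfloor1/b\rfloor\}.
\]
\end{theorem}

\begin{proof}
Let $k=\min\{n,\lfloor1/b\rfloor\}$. If $k\ge1$, then Corollary~\ref{ae} in
$\R^k$ and \eqref{embed} show that almost every point of $\R^k\times\{0\}$
satisfies $\beta(\xi)\ge1/k\ge b$. So the dimension is at least $k$.

For the reverse inequality we may assume that $k<n$. Then $b>1/(k+1)$, and
we can choose $b'$ with $1/(k+1)<b'<b$. For every $d_0$,
\[
\{\xi:\beta(\xi)\ge b\}\subset\bigcup_{d\ge d_0}W_{n,d}(d^{b'}).
\]
If $d_0$ is large, Proposition~\ref{upper} applies to each set in this
countable union. The union therefore has dimension at most
\[
k+\Big(C_2^{\,k+1}\,d_0^{\,1-b'(k+1)}\Big)^{k+1},
\]
which tends to $k$ as $d_0\to\infty$.
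\end{proof}

\end{document}
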